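\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\pdim}{\operatorname{proj\,dim}}
\newcommand{\lotimes}{\otimes^{\mathbf L}}
\newcommand{\shift}{\mathsf\Sigma}
\newcommand{\Dsg}{\mathsf D_{\mathrm{sg}}}
\newcommand{\Mat}{\mathrm M}
\newcommand{\tr}{^{\mathsf T}}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{chunk}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\begin{document}

\title[Koszul complexes and persistence of homology]{Koszul complexes and persistence of homology\\ over local rings}
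\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A noetherian local ring $R$ is Tor-persistent if each finite $R$-module $M$ with $\Tor^R_i(M,M)=0$ for $i\gg0$ has finite projective dimension. Every local ring with residue field of characteristic $2$ is proved to be Tor-persistent. Over every field of any other characteristic, an artinian Gorenstein algebra is constructed that is not. A theorem of Avramov, Iyengar, Nasseh, and Sather-Wagstaff on rings whose Koszul homology is a trivial extension is strengthened, and it is shown that its hypothesis on DG algebra resolutions cannot be dropped.
\end{abstract}

\maketitle

\section*{Introduction}

This paper settles the following problem: Is every commutative noetherian local ring $R$ \emph{Tor-persistent}, in the sense that a finite $R$-module $M$ with $\Tor^R_i(M,M)=0$ for $i\gg0$ must have finite projective dimension? The question goes back to \c Sega \cite{Se}. It motivates the work of Avramov, Iyengar, Nasseh, and Sather-Wagstaff \cite{AINS}, and is posed by them in \cite{AINW}. Positive answers are known for complete intersections \cite{AB}, for rings of small codepth or linkage number \cite{AINW}, and for rings whose maximal ideal has cube zero \cite{LMS}.

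Many of the known cases are deduced from a stronger property, which Golod rings have by \cite{HW,Jo}:
\begin{equation}
\tag{$*$}
\Tor^R_i(M,N)=0\text{ for }i\gg0\text{ implies }\pdim_RM<\infty\text{ or }\pdim_RN<\infty.
\end{equation}
The main theorem of \cite{AINS}, Theorem 5.3 there, derives $(*)$ from two conditions:
\begin{enumerate}
\item[(a)] for some minimal Cohen presentation $\widehat R\cong P/I$, the minimal $P$-free resolution of $\widehat R$ is a DG algebra;
\item[(b)] the Koszul homology algebra of $R$ is a trivial extension $A\ltimes W$, with $W\ne0$ and $A_{\ge1}W=0$.
\end{enumerate}

Theorem \ref{th:dominant} replaces these by a single weaker condition on the Koszul complex. It also strengthens the conclusion to uniform dominance, in the sense of Takahashi \cite{Ta}; the Golod case is a recent theorem of Kobayashi and Mifune \cite{KM}. One would like simply to delete (a), but Theorem \ref{th:flat} shows that (b) alone does not even imply Tor-persistence. This rests on the main result, Theorem \ref{th:main}:

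\medskip
\emph{All local rings with residue field $k$ are Tor-persistent if and only if $k$ has characteristic $2$.}
\medskip

The positive half follows from Theorem \ref{th:power}, on $p$th tensor powers in residue characteristic $p$. It covers mixed characteristic, and it proves the commutative Tachikawa conjecture of Avramov, Buchweitz, and \c Sega \cite{ABS} in residue characteristic $2$; see \cite{BM} for the status of that conjecture. The proof uses the periodic complex of a cyclic group acting on a tensor power, a device that comes from Steenrod's power operations; compare \cite[III.1]{NS}.

The negative half comes from Theorem \ref{th:exact}, which produces a square-zero matrix with prescribed exactness properties. Splitting a tensor square into symmetric and alternating parts was used in \cite{LMS} to prove persistence; here it organizes the counterexample. The rings obtained are very large and are found by a general position argument, so no explicit presentation is given.

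\section{Koszul complexes}

Throughout, $(R,\fm,k)$ is a commutative noetherian local ring. We write $K$, or $K^R$, for the Koszul complex on a minimal generating set of $\fm$, and $e$ for the size of that set. Let $\fn$ be the kernel of the augmentation $K\to k$, and $\mathsf D(K)$ the derived category of DG $K$-modules. The bounded derived category of finite $R$-modules, modulo perfect complexes, is denoted by $\Dsg(R)$.

\begin{theorem}
\label{th:dominant}
Assume that in $\mathsf D(K)$ the DG module $\fn$ is a direct sum of two nonzero objects, or is isomorphic to a shift of $k$.

If $M$ is a finite $R$-module of infinite projective dimension, then in $\Dsg(R)$ the field $k$ is a direct summand of a finite direct sum of shifts of $K\otimes_RM$. In particular, $R$ satisfies $(*)$.
\end{theorem}

As $K\otimes_RM$ is built from $M$ by $e$ extensions, $R$ is then uniformly dominant, with dominant index at most $e$. For Golod rings this is the bound in \cite{KM}. For the analogous situation where $\fm$ itself decomposes, see Nasseh and Takahashi \cite{NT}.

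\begin{corollary}
The conclusion of Theorem \ref{th:dominant} holds if $R$ satisfies \emph{(a)} and the $\HH(K)$-module $\HH_{\ge1}(K)$ is decomposable or has length one. In particular, it holds under \emph{(a)} and \emph{(b)}. It also holds if $R$ is Golod.
\end{corollary}

\begin{proof}
The DG algebras $K$ and $\HH(K)$ are quasi-isomorphic: under (a) by the proof of \cite[5.3]{AINS}, and in the Golod case, where $\HH_{\ge1}(K)^2=0$, by \cite[2.3]{Av1}. The induced equivalence of derived categories respects truncations, so it takes $\fn$ to $\HH_{\ge1}(K)$. Under (b) that module is $A_{\ge1}\oplus W$, and $W$ is a sum of shifts of $k$.
\end{proof}

\begin{chunk}
\label{ch:trunc}
Let $\tau_{\ge t}$ denote soft truncation. If $\HH_i(X)=0$ for $i<t$, then every morphism $X\to Y$ in $\mathsf D(K)$ factors uniquely through $\tau_{\ge t}Y$. In particular, when $\HH_{<0}(X)=0$ one has $\Hom(X,\shift^{-1}k)=0$. A morphism $X\to\fn$ is then determined by its composite with the inclusion $\epsilon\colon\fn\to K$.
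\end{chunk}

\begin{lemma}
\label{le:summand}
Assume $\fn\cong I\oplus J$ in $\mathsf D(K)$, and set $Z=\tau_{\ge t}(I\lotimes_KY)$ for some DG module $Y$. If $\HH(Z)$ is nonzero and finite, then a shift of $J$ is a direct summand of $Z$ in $\Dsg(R)$.
\end{lemma}

\begin{proof}
By \ref{ch:trunc}, the morphisms $\epsilon\otimes1$ and $1\otimes\epsilon$ from $\fn\lotimes_K\fn$ to $\fn$ coincide. On $J\lotimes_KI$ one of them factors through $I$ and the other through $J$. Thus $J\lotimes_KI\to K\lotimes_KI$ is zero.

Let $z\colon\shift^sK\to Z$ represent a nonzero homology class of least degree. The composite $\shift^sJ\to\shift^sK\to Z\to I\lotimes_KY$ factors through $J\lotimes_KI\lotimes_KY\to I\lotimes_KY$, so it is zero. By \ref{ch:trunc}, so is $\shift^sJ\to Z$.

Form a triangle $Z'\to\shift^sK\to Z\to$. We have shown that $\shift^sJ\to\shift^sK$ factors through $Z'$. By the choice of $z$, the augmentation $\shift^sK\to\shift^sk$ factors through $Z$, so $Z'\to\shift^sK$ factors through $\shift^s\fn$. The composite $\shift^sJ\to Z'\to\shift^s\fn$ is the given split inclusion, again by \ref{ch:trunc}. Thus $\shift^sJ$ is a summand of $Z'$, and $Z'\cong\shift^{-1}Z$ in $\Dsg(R)$.
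\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dominant}]
Let $F$ be a minimal free resolution of $M$ and fix $t>e$. Set $P=K\otimes_RF_{\le t}$ and $X=\shift^{-1}(K\otimes_RF_{>t})$, so that $\HH_t(X)\ne0$. The differential of $F$ induces a morphism $X\to P$, whose cone is quasi-isomorphic to $K\otimes_RM$. Hence $X\cong\shift^{-1}(K\otimes_RM)$ in $\Dsg(R)$, and $\HH_i(X)\to\HH_i(P)$ is bijective for $i\ge t$.

The morphism $X\to P$ lands in $\fn P$. Since $P/\fn P$ vanishes in degrees above $t$, the map $\HH_i(\fn P)\to\HH_i(P)$ is injective for $i\ge t$. It follows that
\[
X\cong\tau_{\ge t}(\fn\otimes_KP)\quad\text{in }\mathsf D(K).
\]
If $\fn$ is a shift of $k$, then $X$ is a nonzero sum of shifts of $k$. If $\fn\cong I\oplus J$ with $I$ and $J$ nonzero, we may assume $\tau_{\ge t}(I\otimes_KP)\ne0$. By Lemma \ref{le:summand}, a shift of $J$ is a summand of $X$ in $\Dsg(R)$. The lemma with $Y=K$, $t=0$, and $I$ and $J$ exchanged shows that a shift of $I$ is a summand of $J$. The first assertion follows, as $\shift^{-1}k\cong\fn$ in $\Dsg(R)$.

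Suppose $\Tor^R(M,N)$ is bounded. The complexes $L$ with $\Tor^R(L,N)$ bounded form a thick subcategory containing $R$ and $M$. It therefore contains $k$, so $\pdim_RN$ is finite.
\end{proof}

\section{Tensor powers}

In this section the residue field $k$ has characteristic $p>0$. The ring $R$ need not contain a field.

\begin{theorem}
\label{th:power}
Let $F$ be a bounded below complex of finite free $R$-modules whose differential has image in $\fm F$. If $\HH(F^{\otimes p})$ is bounded, then $F$ is bounded.
\end{theorem}

\begin{corollary}
\label{co:two}
If $k$ has characteristic $2$, then $R$ is Tor-persistent. If, in addition, $R$ has a dualizing complex $D$ with $\operatorname{Ext}^i_R(D,R)=0$ for $i\gg0$, then $R$ is Gorenstein.
\end{corollary}

\begin{proof}
For the first assertion, apply the theorem to a minimal free resolution. For the second, note that $\RHom_R(D,R)\simeq\RHom_R(D\lotimes_RD,D)$. By duality $D\lotimes_RD$ has bounded homology, so $D$ is perfect by the theorem. Hence $R\simeq\RHom_R(D,D)$ has finite injective dimension.
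\end{proof}

The proof of the theorem compares two descriptions of $K\otimes_RF^{\otimes p}$, which we set up next.

\begin{chunk}
Write $F=R\otimes_\BZ V$, where $V$ is a graded free abelian group with a fixed homogeneous basis. Elements of $K_i\otimes(V^{\otimes r})_j$ are said to have \emph{weight} $j$. A map has \emph{type} $(m,w)$ if it raises $i$ by $m$ and lowers the weight by $w$.

The differential of $K\otimes_RF=K\otimes V$ is $\partial+\theta$, where $\partial$ comes from $K$ and $\theta$ from $F$. Since $\fm=\partial(K_1)$, there is a $K$-linear map $\tilde\theta$ of type $(1,1)$ with $\partial\tilde\theta-\tilde\theta\partial=\theta$. The map $\gamma=1-\tilde\theta$ is invertible, and
\[
\gamma^{-1}(\partial+\theta)\gamma=\partial-\sum_{i\ge0}\tilde\theta^{\,i}\theta\tilde\theta.
\]
Taking $p$th tensor powers over $K$ yields an isomorphism of complexes
\[
\gamma^{\otimes p}\colon(K\otimes V^{\otimes p},\partial+\rho_2)\longrightarrow(K\otimes V^{\otimes p},\partial+\rho_1)=K\otimes_RF^{\otimes p}.
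\]
Here $\rho_1$ has type $(0,1)$, while $\rho_2$ and $\gamma^{\otimes p}-1$ are sums of maps of types $(m,w)$ with $0<w\le2m$. All these maps commute with the cyclic permutation $\sigma$ of the tensor factors, taken with the usual signs.
\end{chunk}

\begin{chunk}
Set $W=V^{\otimes p}\xi_0\oplus V^{\otimes p}\xi_1$, where $\xi_i$ has parity $i$ and weight $0$. It is a $\BZ/2$-graded complex, with differential
\[
b(x\xi_0)=(-1)^{|x|}(1-\sigma)(x)\,\xi_1,\qquad
b(x\xi_1)=(-1)^{|x|}(1+\sigma+\dots+\sigma^{p-1})(x)\,\xi_0.
\]
On $K\otimes W$ we get differentials $D_a=\partial+b+\rho_a$ for $a=1,2$, and $D_1\gamma^{\otimes p}=\gamma^{\otimes p}D_2$.

For a basis element $v$ of $V$ one has $\sigma(v^{\otimes p})=(-1)^{(p-1)|v|}v^{\otimes p}$. Thus the two elements $v^{\otimes p}\xi_i$ can be named $v'$ and $v''$ so that
\[
b(v')=0,\qquad b(v'')=\pm p\,v',\qquad\text{and $v'$ has the parity of $|v|$}.
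\]
Let $\ov W$ be the span of all the $v'$ and $v''$. The other basis tensors of $V^{\otimes p}$ span a free module over $\BZ[\sigma]/(\sigma^p-1)$, so they give a contractible complement of $\ov W$ in $W$. We thus have a contraction $(\iota,\pi,s)$ of $(K\otimes W,\partial+b)$ onto $(K\otimes\ov W,\partial+b)$, in the sense of \ref{ch:perturb}, by maps of type $(0,0)$.
\end{chunk}

\begin{lemma}
\label{le:cycle}
For each basis element $v$ of $V_j$ there is a $D_1$-cycle $z$ in $K\otimes W$ such that $z-v'$ is a sum of terms with weights in the interval $[\,p(j-e-1)-2e,\ pj\,)$.
\end{lemma}

\begin{proof}
Weights are bounded below, so \ref{ch:perturb} applies to $\rho_a$. It gives a differential $\ov D_a=\partial+b+\mu_a$ on $K\otimes\ov W$ and chain maps $\iota_a$ and $\pi_a$. By the formulas there, $\mu_1$ is a sum of maps of types $(0,w)$ with $w>0$, while $\mu_2$ and $\iota_2-\iota$ are sums of maps of types $(m,w)$ with $0<w\le2m$. The map $g=\pi_1\gamma^{\otimes p}\iota_2$ satisfies $g\ov D_2=\ov D_1g$, and $g-1$ lowers weights.

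For each basis element $u$ of $V$, assign to $K_i\otimes u'$ the \emph{level} $i+|u|$ and to $K_i\otimes u''$ the level $i+|u|+1$. Levels reduce modulo $2$ to parities, and $\partial+b$ changes levels by $-1$. Weights in $\ov W$ are multiples of $p$. The components of a map of type $(m,pq)$ change levels by $m-q-1$, $m-q$, or $m-q+1$, and the first value does not occur on $K\otimes u'$. This has two consequences.
\begin{enumerate}
\item For $\mu_1$ we have $m=0$ and $q\ge1$. As $\mu_1$ is odd, all components of $\ov D_1$ change levels by at most $-1$.
\item For $\mu_2$ we have $m\ge pq/2\ge q$. Thus all components of $\ov D_2$ change levels by at least $-1$, and the component $\ov D$ that changes them by exactly $-1$ annihilates $v'$.
\end{enumerate}

Let $\mathcal A_-$, respectively $\mathcal A_+$, consist of the weight-lowering endomorphisms of $K\otimes\ov W$ all of whose components change levels by amounts $\le0$, respectively $>0$. Both $1+\mathcal A_-$ and $1+\mathcal A_+$ are groups. There is a factorization $g=g_-g_+$ with $g_\pm\in1+\mathcal A_\pm$. Indeed, if a subscript $w$ indicates the part that lowers weights by $w$, the factors are determined recursively by
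\[
g_{-,w}+g_{+,w}=g_w-\sum_{0<w'<w}g_{-,w'}\,g_{+,w-w'}.
\]
We obtain
\[
g_+\ov D_2g_+^{-1}=g_-^{-1}\ov D_1g_-.
\]
By (2) the left side changes levels by at least $-1$, and by (1) the right side changes them by at most $-1$. Hence both sides equal $\ov D$, and $g_+^{-1}(v')$ is a $\ov D_2$-cycle.

Set $z=\gamma^{\otimes p}\iota_2g_+^{-1}(v')$. This is a $D_1$-cycle, and $z-v'$ has weights less than $pj$. The terms of $g_+^{-1}(v')$ have levels at least $j$, and hence weights at least $p(j-e-1)$. Since $K_i=0$ for $i>e$, the map $\gamma^{\otimes p}\iota_2$ lowers weights by at most $2e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:power}]
The complex $X=K\otimes_RF^{\otimes p}$ has bounded homology. If $F$ is unbounded, choose $j$ with $V_j\ne0$ and $\HH_i(X)=0$ for all $i\ge p(j-e-1)-2e$. Take $v$ and $z$ as in Lemma \ref{le:cycle}.

Grade $K\otimes W=X\xi_0\oplus X\xi_1$ by the degree in $X$, which is never less than the weight. The map $b$ preserves this degree and $\partial+\rho_1$ lowers it by one. The lowest component of $z$ is therefore a cycle of $X\xi_0\oplus X\xi_1$ for $\partial+\rho_1$, and so is a boundary. Subtracting a $D_1$-boundary from $z$ thus raises its lowest degree. After finitely many steps we find $y$ such that $z-D_1(y)$ lies in degrees greater than $pj$.

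The coefficient of $v'$ in $z$ is $1$, so the same holds for $D_1(y)$. However, $\partial$ and $\rho_1$ have images in $\fm(K\otimes W)$, and the coefficient of $v'$ in $b(y)$ is a multiple of $p\in\fm$. This is a contradiction.
\end{proof}

\section{Square-zero matrices}

\emph{In this section and the next, $k$ is an algebraically closed field of characteristic different from $2$.} Unadorned tensor products are over $k$, and $(-)^\vee$ denotes the $k$-dual.

\begin{chunk}
Fix $n\ge4$ and set $\Mat=\Mat_n(k)$. Let $t=(t_{ij})$ be an $n\times n$ matrix of indeterminates, and $U$ the quotient of $k[t_{ij}]$ by the entries of $t^2$. The ring $U$ is standard graded. We call the graded pieces of a graded $U$-module its \emph{layers}.

For a $U$-module $N$, let $\Mat(N)$ be the complex with $\Mat\otimes N$ in each degree $a\in\BZ$ and
\[
\partial_a(u)=tu+(-1)^aut\tr.
\]
Set $\eta_a=(-1)^{a(a+1)/2}$ and $G_a=\{u\in\Mat\mid u\tr=\eta_au\}$. On $G_a\otimes N$ one has $\partial_a(u)=tu+\eta_{a-1}(tu)\tr$. Hence these spaces form a subcomplex $C(N)$ of period $4$, and
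\[
\Mat(N)=C(N)\oplus\shift^2C(N).
\]
When $N$ has finite length, let $h(N)$ be the sequence $(\dim_k\HH_aC(N))_{a\in\BZ}$. Set $\beta=h(k)$, so that $\beta_a=(n^2+\eta_an)/2$. The shift operator $(\zeta h)_a=h_{a-1}$ satisfies
\begin{equation}
\label{eq:cubic}
(\zeta-1)(\zeta^2+1)\beta=0.
\end{equation}
\end{chunk}

\begin{lemma}
\label{le:linear}
The complex $\Mat(U)$ has no homology in layer $1$.
\end{lemma}

\begin{proof}
Let $u$ be a matrix of linear forms with $tu+\kappa ut\tr=0$ over $U$, where $\kappa=\pm1$. Let $E_i$ be the span of the $i$th row of $t$. For $r\ne s$, the $(r,s)$ entry gives an identity in $k[t_{ij}]$,
\begin{equation}
\label{eq:entry}
\sum_lt_{rl}u_{ls}+\kappa\sum_lt_{sl}u_{rl}=\sum_{i,j}c_{ij}\sum_lt_{il}t_{lj},
\end{equation}
with scalars $c_{ij}$ that depend on $(r,s)$. Comparing coefficients of $t_{ii}t_{ij}$ gives $c_{ij}=0$ for $i\ne r,s$. Modulo $E_s$, the identity then becomes a relation on the variables $t_{r1},\dots,t_{rn}$. Such relations are Koszul, so
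\begin{equation}
\label{eq:column}
u_{ls}-\sum_jt_{lj}c_{rj}\in E_r+E_s\quad\text{for all }l.
\end{equation}
As $n\ge4$, varying $r$ yields $u_{ls}\in E_l+E_s$. It also shows that for $l\ne s$ the component of $u_{ls}$ in $E_l$ is $\sum_jt_{lj}v_{js}$, with scalars $v_{js}$ independent of $l$. After subtracting the boundary $tv-\kappa vt\tr$, we may assume $u_{ls}\in E_s$ for all $l$ and $s$.

Now \eqref{eq:column}, with $l\ne r,s$, forces $c_{rj}=0$. The component of \eqref{eq:entry} in $E_rE_s$ then shows that $\sum_lt_{rl}u_{ls}$ lies in $t_{sr}E_r$, whence $u_{ls}\in kt_{sr}$ for all $l$. This holds for every $r\ne s$, so $u=0$.
\end{proof}

\begin{chunk}
We now specify $n$. The complex number $\omega=(8+\mathrm i)/7$ has modulus greater than $1$ and argument in $(0,\pi/4)$, so the convex hull of its powers is $\mathbb C$. Choose $m\ge6$ with $m\equiv2\pmod4$ such that $-\mathrm i$ is interior to the convex hull of $1,\omega,\dots,\omega^{m-1}$. Set $n=4^m$.

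Write $-\mathrm i=\sum_{r<m}\lambda_r\omega^r$, with positive rational numbers $\lambda_r$ of sum $1$. Choose an integer $c>0$ such that all $c_r=c\lambda_r7^{-r}$ are integers. The polynomial $\sum c_r(8-z)^r-cz$ vanishes at $1$ and $\pm\mathrm i$, so \eqref{eq:cubic} gives
\begin{equation}
\label{eq:relation}
\sum_{r=0}^{m-1}c_r(8-\zeta)^r\beta=c\,\zeta\beta,\qquad\text{with all }c_r>0.
\end{equation}
\end{chunk}

\begin{chunk}
\label{ch:blocks}
Give $E=\Mat_4(k)$ the $\BZ/2$-grading defined by conjugation with $\varepsilon=\operatorname{diag}(1,1,-1,-1)$. Its odd part $L$ has dimension $8$. For homogeneous $u\in E$ and $1\le\alpha\le m$ set
\[
u^{(\alpha)}=(\varepsilon^{|u|})^{\otimes(\alpha-1)}\otimes u\otimes1^{\otimes(m-\alpha)}\in\Mat.
\]
These embeddings of $E$ commute with transposition. The products $u_1^{(1)}\cdots u_m^{(m)}$ identify $\Mat$ with the $\BZ/2$-graded tensor product of $m$ copies of $E$. In particular, the images $L_1,\dots,L_m$ of $L$ are independent and anticommute with each other.

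Set $A=k\ltimes L^\vee$ and $S=A^{\otimes m}$. Let $x$ run over a basis of $L$, and let $x^\vee_\alpha$ be the dual basis in the $\alpha$th factor of $S$. The matrix $\sum_{\alpha,x}x^{(\alpha)}\otimes x^\vee_\alpha$ has square zero, so it defines a surjection $U\to S$. Grade $A^\vee=L\oplus k$ with $L$ in layer $0$ and $k$ in layer $1$, and form the graded $S$-modules
\[
Y^{(r)}=(A^\vee)^{\otimes r}\otimes k^{\otimes(m-r)}\quad\text{for }0\le r<m.
\]
We say that a module is \emph{admissible} if it is a finite direct sum of copies of these.

Let $\Gamma$ be the group generated by the invertible matrices in $L_1\cup\dots\cup L_m$. It spans $\Mat$, so it acts irreducibly on $k^n$. Conjugation by $\Gamma$ preserves each $L_\alpha$, so $\Gamma$ acts on admissible modules $Y$. Together with the action $u\mapsto gug\tr$ on $G_a$, this gives an action on the complex $C(Y)$. Likewise, transposition on $L$ induces involutions of $S$ and $Y$ that are compatible with the automorphism $t\mapsto t\tr$ of $U$.
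\end{chunk}

\begin{lemma}
\label{le:kunneth}
The homology of $\Mat(S)$ lies in layer $m$. That of $\Mat(Y^{(r)})$ lies in layer $0$, and $h(Y^{(r)})=(8-\zeta)^r\beta$.
\end{lemma}

\begin{proof}
Let $N=N_1\otimes\dots\otimes N_m$, with each $N_\alpha$ equal to $A$, $A^\vee$, or $k$. Since $t$ acts through odd matrices, $\Mat(N)$ is the sum of two subcomplexes on which $\kappa=(-1)^{a+|u|}$ is constant. Each one unfolds the $\BZ/2$-graded complex $\Mat\otimes N$ with differential $u\mapsto tu+\kappa(-1)^{|u|}ut\tr$.

For $x\in L$ and $u\in E$ set $\delta_x(u)=xu+\kappa(-1)^{|u|}ux\tr$. For $u=u_1^{(1)}\cdots u_m^{(m)}$ the sign rule gives
\[
x^{(\alpha)}u+\kappa(-1)^{|u|}u(x^{(\alpha)})\tr
=(-1)^{|u_1|+\dots+|u_{\alpha-1}|}\,u_1^{(1)}\cdots\delta_x(u_\alpha)^{(\alpha)}\cdots u_m^{(m)}.
\]
Thus $\Mat\otimes N$ is the tensor product of the complexes $E\otimes N_\alpha$, with differentials $\sum_x\delta_x\otimes x^\vee$.

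For $N_\alpha=A$ the differential $E\to E\otimes L^\vee$ is injective. Indeed, suppose $xu\pm ux\tr=0$ for all $x\in L$. Taking for $x$ the odd matrix unit in position $(i,j)$ gives $u_{jl}=0$ for $l\ne i$. There are two choices of $i$ for each $j$, so $u=0$. Dually, as $L$ is stable under transposition, for $N_\alpha=A^\vee$ the differential $E\otimes L\to E$ is surjective. The K\"unneth formula now locates the homology.

The $j$th layer of $Y^{(r)}$ has dimension $\binom rj8^{r-j}$. The formula for $h(Y^{(r)})$ is the Euler characteristic of $G_a\otimes Y^{(r)}_0\to G_{a-1}\otimes Y^{(r)}_1\to\cdots$.
\end{proof}

\begin{chunk}
Set $J=\Ker(U\to S)$, $B=U/J_{\ge3}$, and $T=J_2\oplus B_m\subseteq B$. Thus $B_j=U_j$ for $j\le2$ and $B_j=S_j$ for $j\ge3$. The space $T$ annihilates $B_{\ge1}$ and every admissible module.
\end{chunk}

\begin{lemma}
\label{le:ring}
The map $G_a\otimes T\to\HH_aC(B)$ is surjective for each $a$. There exist an admissible module $Y$ and an integer $q\ge0$ with $h(Y)=\zeta\,h(B\oplus k^q)$.
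\end{lemma}

\begin{proof}
By Lemmas \ref{le:kunneth} and \ref{le:linear}, $C(B)$ has no homology in layers $0$ and $1$. A cycle in layer $j$, with $2\le j<m$, becomes a boundary in $C(S)$. It is therefore homologous to a cycle with entries in $\Ker(B_j\to S_j)$, which is $J_2$ for $j=2$ and is zero otherwise. This proves the first assertion, and shows that the homology lies in layers $2$ and $m$.

As $m\equiv2\pmod4$, Euler characteristics give
\[
h(B)_a=\sum_j(-1)^j\dim_kB_j\cdot\beta_{a+2-j}.
\]
Thus $\zeta h(B)$ lies in $\BZ[\zeta]\beta$. By \eqref{eq:cubic} it is an integer combination of the sequences $(8-\zeta)^r\beta$ with $r\le2$. Adding a large multiple of \eqref{eq:relation} makes all coefficients non-negative, and Lemma \ref{le:kunneth} then yields $Y$.
\end{proof}

For $x\in\Mat$ define $\partial_x\colon G_a\to G_{a-1}$ by $\partial_x(u)=xu+(-1)^aux\tr$. For a subspace $G'\subseteq G_a$ set $\Delta G'=\sum_{x\in\Mat}\partial_x(G')$.

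\begin{lemma}
\label{le:expand}
If $G'$ and $G''$ are nonzero subspaces of $G_a$, then $\Delta G'\cap\Delta G''\ne0$. If $G'$ is nonzero and $\Gamma$-stable, then $\Delta G'=G_{a-1}$.
\end{lemma}

\begin{proof}
Let $V'\subseteq k^n$ be the span of the columns of the matrices in $G'$, and define $V''$ likewise. Taking $x$ of rank one shows that $\Delta G'$ is spanned by the matrices $[f,f']=ff'{}\tr+\eta_{a-1}f'f\tr$ with $f\in k^n$ and $f'\in V'$. Choose nonzero $f'\in V'$ and $f''\in V''$. If they are independent, then $[f'',f']$ is a nonzero element of the intersection. Otherwise $[f,f']$ is one, for any $f\notin kf'$. When $G'$ is $\Gamma$-stable, so is $V'$, and hence $V'=k^n$.
\end{proof}

\section{Socle extensions}

The homology of $C(B)$ comes from the socle of $B$, while that of an admissible module is detected on its generators. In this section we make the two cancel.

\begin{theorem}
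\label{th:exact}
There is an artinian Gorenstein local $k$-algebra $Q$, and a homomorphism $U\to Q$ taking each $t_{ij}$ into the maximal ideal, such that $\Mat(Q)$ is exact.
\end{theorem}

The proof uses the following maps, which will turn out to be connecting homomorphisms.

\begin{chunk}
Let $Y$ be admissible. Let $X$ be $k^q$ or $B\oplus k^q$, and let $T_X$ be $k^q$ or $T\oplus k^q$, respectively. Each element $\phi=\sum x\otimes f$ of $\Mat\otimes\Hom_k(Y_0,T_X)$ defines maps
\[
\eth^\phi_a\colon\HH_aC(Y)\subseteq G_a\otimes Y_0\xrightarrow{\ \sum\partial_x\otimes f\ }G_{a-1}\otimes T_X\twoheadrightarrow\HH_{a-1}C(X).
\]
They are linear in $\phi$ and depend only on $a$ modulo $4$.

A \emph{bridge} is a triple $(k^q,Y,\phi)$ for which every $\eth^\phi_a$ is bijective. Given a bridge, a vector $\tau\in k^q$, and a linear form $\lambda\in Y_0^\vee$, we get a \emph{transfer}
\[
G_{a-1}\to G_a,\qquad u\mapsto(1\otimes\lambda)(\eth^\phi_a)^{-1}(u\otimes\tau).
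\]
\end{chunk}

\begin{lemma}
\label{le:bridge}
There is a bridge in which $Y$ has $Y^{(0)}=k$ as a direct summand.
\end{lemma}

\begin{proof}
Set $Y=\bigoplus_r(Y^{(r)})^{c_r}$ and $X=k^c$. Fix $a$ and set $P=\HH_aC(Y)$. By \eqref{eq:relation} it has the same dimension as $G_{a-1}\otimes X$. Let $\mathcal B$ be the vector space of all the maps $\eth^\phi_a$.

On subspaces $P'\subseteq P$, consider $d(P')=\dim P'-\dim\mathcal B(P')$. This function satisfies
\[
d(P'+P'')+d(P'\cap P'')\ge d(P')+d(P''),
\]
so there is a largest subspace $P'$ at which it attains its maximum. As $\Gamma$ normalizes $\mathcal B$, this subspace is $\Gamma$-stable, and hence so is $G'=\sum_{\lambda\in Y_0^\vee}(1\otimes\lambda)P'$. If $P'\ne0$, then Lemma \ref{le:expand} gives $\mathcal B(P')=\Delta G'\otimes X=G_{a-1}\otimes X$. In either case $d(P')\le0$.

Replacing $(X,Y)$ by $(X^l,Y^l)$ replaces $\mathcal B$ by $\mathcal B\otimes\Mat_l(k)$. By \ref{ch:ncrank}, for sufficiently divisible $l$ the map $\eth^\phi_a$ is bijective on a nonempty open set of elements $\phi$. The four open sets, for $a$ modulo $4$, have a common point.
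\end{proof}

\begin{lemma}
\label{le:transfer}
For $0\ne u\in G_a$ and $0\ne\mu\in G_{a-1}^\vee$ there exist $x,y\in\Mat$ and a transfer $w$ with $\mu(\partial_yw\partial_xu)\ne0$.
\end{lemma}

\begin{proof}
Let $\mathcal W\subseteq\Hom_k(G_{a-1},G_a)$ be the span of the transfers of all bridges. It is normalized by $\Gamma$, since $\Gamma$ permutes the bridges. The bridge of Lemma \ref{le:bridge} shows that $\mathcal W(v)\ne0$ for $v\ne0$, and that $\mathcal W(G_{a-1})=G_a$.

Let $w$ and $w'$ be the transfers given by $(X,Y,\phi,\tau,\lambda)$ and $(X',Y',\phi',\tau',\lambda')$. On $(X\oplus X',Y\oplus Y')$, the element $\phi+\phi'+x\otimes\lambda(-)\tau'$ gives block triangular maps, so it defines a bridge. Its transfer for $(\tau,\lambda')$ is $-w'\partial_xw$. Thus $\mathcal W\partial_x\mathcal W\subseteq\mathcal W$.

Call a subspace $G'\subseteq G_a$ \emph{closed} if $\mathcal W(\Delta G')\subseteq G'$. If $G'$ and $G''$ are nonzero and closed, then $G'\cap G''$ is closed and contains $\mathcal W(\Delta G'\cap\Delta G'')$. The latter is nonzero by Lemma \ref{le:expand}. There is therefore a smallest nonzero closed subspace. It is $\Gamma$-stable, so by that lemma it contains $\mathcal W(G_{a-1})=G_a$.

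The subspace $\mathcal W(\Delta(ku))$ is nonzero and closed, so it equals $G_a$. It remains to note that $\Delta G_a=G_{a-1}$.
\end{proof}

\begin{lemma}
\label{le:cancel}
For some triple $(B\oplus k^q,Y,\phi)$, every $\eth^\phi_a$ is bijective.
\end{lemma}

\begin{proof}
By Lemma \ref{le:ring} there are triples $(X,Y,\phi)$ with $X=B\oplus k^q$ and $h(Y)=\zeta h(X)$. Choose one that minimizes $\sum_{a=0}^3\dim\Ker\eth^\phi_a$, and suppose that some $\eth^\phi_a$ is not bijective.

Pick $0\ne v\in\Ker\eth^\phi_a$ and a linear form $\xi\ne0$ that vanishes on the image of $\eth^\phi_a$. Choose $\lambda\in Y_0^\vee$ with $u=(1\otimes\lambda)v\ne0$. Choose $\tau\in T_X$ such that the form $\mu=\xi([-\otimes\tau])$ on $G_{a-1}$ is nonzero. Take $x,y,w$ from Lemma \ref{le:transfer}, with $w$ given by $(X',Y',\phi',\tau',\lambda')$.

For $s\in k$ consider on $(X\oplus X',Y\oplus Y')$ the element
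\[
\phi+\phi'+x\otimes\lambda(-)\tau'+s\,y\otimes\lambda'(-)\tau.
\]
Its map in degree $b$ has the invertible diagonal block $\eth^{\phi'}_b$. Eliminating that block identifies the kernel with the kernel of $\eth^\phi_b-s\Xi_b$, where $\Xi_b$ does not depend on $s$ and
\[
\xi(\Xi_av)=\mu(\partial_yw\partial_xu)\ne0.
\]
For all but finitely many $s$, the rank of $\eth^\phi_b-s\Xi_b$ is at least that of $\eth^\phi_b$ for every $b$. It is strictly greater for $b=a$, because $\Xi_a$ induces a nonzero map from the kernel of $\eth^\phi_a$ to its cokernel. This contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exact}]
Take $X=B\oplus k^q$ and $Y$ as in Lemma \ref{le:cancel}. View an element $\phi$ of $\Mat\otimes\Hom_k(Y_0,T_X)$ as a matrix of maps $\phi_{ij}\colon Y_0\to T_X$. The ring $B\ltimes(k^q\oplus Y)$ has maximal ideal
\[
\mathfrak q=B_1\oplus B_{\ge2}\oplus k^q\oplus Y_0\oplus Y_{\ge1},
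\]
and $\mathfrak qT_X=0$. The $t_{ij}$ form a basis of $B_1$. Define a symmetric bilinear map $\mathfrak q\times\mathfrak q\to T_X$ by $\langle t_{ij},y\rangle=\phi_{ij}(y)$ for $y\in Y_0$, and by zero on all other pairs of summands. It vanishes when either argument lies in $\mathfrak q^2+T_X$.

The product $r*r'=rr'+\langle r,r'\rangle$ on $\mathfrak q$ is commutative and satisfies $(r*r')*r''=rr'r''$. It thus defines an artinian local $k$-algebra $Q_\phi$ that contains $B$ as a subalgebra. There is an exact sequence of $U$-modules
\[
0\longrightarrow X\longrightarrow Q_\phi\longrightarrow Y\longrightarrow0,
\]
and the connecting maps of the induced sequence of complexes $C(-)$ are the $\eth^\phi_a$. Hence $\Mat(Q_\phi)$ is exact for $\phi$ in a nonempty open set $\Omega$.

The involutions given by transposition, see \ref{ch:blocks}, define an isomorphism of rings $Q_\phi\to Q_{\phi^*}$ taking $t\tr$ to $t$, where $\phi\mapsto\phi^*$ is a linear involution. Choose $\phi$ with both $\phi$ and $\phi^*$ in $\Omega$. The complex formed from $Q_\phi$ with $t\tr$ in place of $t$ is then exact as well. Up to a shift, its $k$-dual is $\Mat(Q_\phi^\vee)$. The Gorenstein ring $Q=Q_\phi\ltimes Q_\phi^\vee$ therefore has the desired property.
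\end{proof}

\section{Local rings}

We can now answer the question posed in the introduction.

\begin{theorem}
\label{th:main}
Let $k$ be a field.
\begin{enumerate}
\item If $\operatorname{char}k=2$, then every local ring with residue field $k$ is Tor-persistent.
\item If $\operatorname{char}k\ne2$, then there exist an artinian Gorenstein local $k$-algebra $R$ with residue field $k$, and a finite $R$-module $M$ of infinite projective dimension, such that $\Tor^R_i(M,M)=0$ for all $i\ge1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is contained in Corollary \ref{co:two}.

For (2), first let $k$ be algebraically closed, and take $Q$ from Theorem \ref{th:exact}. Set $R=Q[y]/(y^2)$, and let $M$ be $Q^n$ with $y$ acting by the matrix $t$. Over $Q[y]$ the matrices $y-t$ and $y+t$ form a matrix factorization of the regular element $y^2$. Thus $M$ has the minimal free resolution
\[
\cdots\longrightarrow R^n\xrightarrow{\,y-t\,}R^n\xrightarrow{\,y+t\,}R^n\xrightarrow{\,y-t\,}R^n\longrightarrow0.
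\]
Identify $R^n\otimes_RM$ with $\Mat_n(Q)$, so that $t$ acts by $u\mapsto tu$ and $y$ by $u\mapsto ut\tr$. Up to signs, the tensor product of the resolution with $M$ is the non-negative part of $\Mat(Q)$. Hence $\Tor^R_i(M,M)=0$ for $i\ge1$.

In general, let $k_0$ be the prime field of $k$. An example over $\ov{k_0}$ is defined over a finite Galois extension $k'$ of $k_0$. Form the tensor product over $k'$ of the Galois conjugates of $R$, and that of the conjugates of $M$. The ring obtained is artinian Gorenstein local with residue field $k'$. By the K\"unneth formula, the module has infinite projective dimension and vanishing higher self-Tor. Both carry semilinear Galois actions, so they descend to $k_0$. It remains to extend scalars to $k$.
\end{proof}

\begin{remark}
The complex $C(Q)$ is minimal and exact. It gives a periodic $Q$-module whose Betti numbers repeat the pattern $\binom{n+1}2,\binom n2,\binom n2,\binom{n+1}2$. Thus a bounded Betti sequence need not be eventually constant, nor eventually non-decreasing; these questions are discussed in \cite{Ra} and \cite[\S4.3]{Av2}. Growth problems for Betti numbers are also the subject of the recent preprint \cite{Ki}, and no priority is claimed for this by-product.
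\end{remark}

The last theorem shows that condition (a) cannot be removed from \cite[5.3]{AINS}.

\begin{theorem}
\label{th:flat}
Every local ring $Q$ has a local extension $R$, with the same residue field, that is finite free over $Q$ and satisfies \emph{(b)}.

Consequently, over every field $k$ there is an artinian local algebra that satisfies \emph{(b)} but not $(*)$. When $\operatorname{char}k\ne2$, there is one that satisfies \emph{(b)} and is not Tor-persistent.
\end{theorem}

\begin{proof}
Let $F$ be the minimal free resolution over $Q$ of the residue field $k$, and fix $l>\operatorname{edim}Q$. Set $S=Q[x_0,\dots,x_l]/(x_0^2,\dots,x_l^2)$ and $N=F_0\oplus\dots\oplus F_l$. Let $x_j$ act on $F_j$ as the differential of $F$, and as zero on the other summands. All products $x_ix_j$ act as zero, so $N$ is an $S$-module. Set $R=S\ltimes N$.

The algebra $K^R$ is obtained from $K^S\otimes_SR$ by adjoining exterior variables $\upsilon_i$, whose boundaries form a $Q$-basis of $N$. Let $\xi_j\in K^S_1$ be the variable with $\partial\xi_j=x_j$, and let $f$ be the generator of $F_0$. The element $w=\xi_0f$ is a cycle. Its class in $\HH_1(K^R)$ is nonzero, because its image in $\fm/\fm^2\otimes_k\fm/\fm^2$ is not an alternating tensor. We show that $[w]\cdot\HH_{\ge1}(K^R)=0$. This gives (b), with $W=k[w]$ and $A$ any graded complement of $W$.

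The algebra $\HH(K^S)$ is generated by $\HH(K^Q)$ and the classes of the cycles $x_j\xi_j$, and $x_j\xi_jw=0$. The elements $\xi_0\xi_1\cdots\xi_jF_j$, for $0\le j\le l$, generate over $K^Q$ a subcomplex of $K^S\otimes_SN$. It is isomorphic to a shift of $K^Q\otimes_QF_{\le l}$, whose homology in degrees below $l$ is that of $K^Q\otimes_Qk$. A cycle $z\in K^Q$ of positive degree maps to zero in $K^Q\otimes_Qk$, so $zw$ is a boundary. It follows that $zw$ is a boundary in $K^S\otimes_SN$ for every cycle $z$ in $\fm_SK^S$.

A cycle of positive degree in $K^R$ lies in $\fm K^R$. It can thus be written as $z'+\sum_I\upsilon_Iz_I$, where $z'\in NK^R$, the $\upsilon_I$ are distinct monomials, and the $z_I$ are cycles in $\fm_SK^S$. As $N^2=0$, we have $z'w=0$, and each $\upsilon_Iz_Iw$ is a boundary. This proves the first assertion.

Flat local base change preserves Betti numbers and vanishing of Tor. For the other assertions, take $Q=k[x,y]/(x^2,y^2)$ with the modules $Q/(x)$ and $Q/(y)$, or take for $Q$ the ring of Theorem \ref{th:main}(2).
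\end{proof}

\appendix

\section{On perturbations and spaces of matrices}

Here we state two known results that are used in the text.

\begin{chunk}
\label{ch:perturb}
A \emph{contraction} of a $\BZ/2$-graded complex $(N,d)$ onto a complex $(\ov N,\ov d)$ consists of chain maps $\iota\colon\ov N\to N$ and $\pi\colon N\to\ov N$ and an odd map $s\colon N\to N$, such that
\[
\pi\iota=1,\qquad\iota\pi-1=ds+sd,\qquad s\iota=0,\qquad\pi s=0,\qquad s^2=0.
\]
Let $\rho$ be an odd endomorphism of $N$ such that $(d+\rho)^2=0$ and $s\rho$ is locally nilpotent. The perturbation lemma, see \cite{Gu,Cr}, asserts that
\[
\ov d+\sum_{l\ge0}\pi\rho(s\rho)^l\iota
\]
is a differential on $\ov N$. It also asserts that $\sum_{l\ge0}(s\rho)^l\iota$ and $\sum_{l\ge0}\pi(\rho s)^l$ are chain maps with respect to this differential and $d+\rho$.
\end{chunk}

\begin{chunk}
\label{ch:ncrank}
Let $P$ and $\widetilde P$ be vector spaces of the same finite dimension over an algebraically closed field $k$, and let $\mathcal B\subseteq\Hom_k(P,\widetilde P)$ be a subspace. For $P'\subseteq P$, write $\mathcal B(P')$ for the sum of the images of $P'$ under the maps in $\mathcal B$.

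If $\dim\mathcal B(P')\ge\dim P'$ for every subspace $P'\subseteq P$, then for some $l\ge1$ the space $\mathcal B\otimes\Mat_l(k)$ contains an isomorphism $P\otimes k^l\to\widetilde P\otimes k^l$. The same then holds for every multiple of $l$. This is the characterization of full non-commutative rank; see \cite[\S\S1.2--1.3]{IQS} for the statement and its sources.
\end{chunk}

\end{document}
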